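\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Random Generation in Finite Groups\\ with a Linear Number of Group Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Hash}{Hash}
\newcommand{\inv}{^{-1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}

\begin{document}
\maketitle

\begin{abstract}
We show that an $\eps$-uniform random element of a black box group $G$ with
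$k$ generators can be produced with $O(k+\log|G|+\log(1/\eps))$ group
operations. The algorithm has a deterministic precomputation of $O(k)$
operations and no probability of failure. A variation produces an exactly
uniform element with an expected $O(k+\log|G|)$ operations, which is optimal.
The best earlier bounds were quadratic, either in $\log|G|$ (Cooperman, Dixon)
or in~$k$ (Marcinkowski and Mizerka). As usual, $|G|$ stands for a known upper
bound on the group order.

The algorithm runs product replacement on a constant number of registers, and
feeds the registers from an error-correcting encoding of the generators. As an
application, every element of a finite group has a straight-line program of
length $O(\log|G|)$ over every generating set.
\end{abstract}

\section{Introduction}

Most randomized algorithms for finite groups begin by asking for random group
elements, although their input is only a list of generators. This paper
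determines, up to a constant factor, how many group operations it takes to get
from the generators to a random element.

The elements of a \emph{black box group} are handled by an oracle. A
\emph{group operation} is one call to the oracle: a multiplication, an
inversion or an identity test. Throughout, $G$ is given by a list $S$ of
$k\ge1$ generators and an integer $L\ge1$ with $|G|\le2^L$. For example, $L$
may be the length of the strings that encode the elements. A random variable on
a finite set $\Omega$ is \emph{$\eps$-uniform} if it takes each value with
probability between $(1-\eps)/|\Omega|$ and $(1+\eps)/|\Omega|$. Logarithms are
to base~2.

The main result is Theorem~\ref{thm:main}. After $O(k)$ group operations of
deterministic precomputation, independent $\eps$-uniform elements cost
\[
   O\bigl(L+\log(1/\eps)\bigr)
\]
group operations each. The implied constants are absolute. An exactly uniform
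element costs $O(k+L)$ operations in expectation (Corollary~\ref{cor:exact}).
Conversely, $\Omega(k+L)$ operations are needed even for $\eps=1/2$
(Theorem~\ref{thm:lower}). The constants in our upper bounds are enormous, so
the contribution is an asymptotic one.

\subsection{Previous work}

Babai~\cite{Bab91} gave the first algorithm with a polynomial bound, namely
$O(L^5)$. The main theorem of Cooperman~\cite{Coo02}, which we improve here,
concerns his Fibonacci cube algorithm. It uses a randomized precomputation of
$O(L^2+kL)$ operations, which may fail, and then $O(L\log(1/\eps))$ operations
per element. Dixon~\cite{Dix08} gave a complete analysis of a version of that
algorithm. Its precomputation is also quadratic in~$L$.

A second line of work starts from the product replacement heuristic of Celler
et al.~\cite{CLMNO95}. Lubotzky and Pak~\cite{LP01} observed that Kazhdan's
property~(T) for automorphism groups of free groups would imply rapid mixing of
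the underlying walk on generating tuples. Property~(T) was proved in rank~5 by
Kaluba, Nowak and Ozawa~\cite{KNO19}, and in all higher ranks by Kaluba, Kielak
and Nowak~\cite{KKN21}. Marcinkowski and Mizerka~\cite{MM25} then treated a
variant with an accumulator. For $k>5$, it produces a group element within
total variation distance $\eps$ of uniform in $O(k^2L+k\log(1/\eps))$
operations. They also showed that the spectral gap behind this bound has the
right order. Thus a bound linear in $L$ was known for bounded~$k$, while for
$\sqrt L\le k\le L$ the best of these bounds is $O(L^2)$.

Our proof uses the quantitative form of~\cite{KKN21}, and it borrows several
other ideas. Angles between fixed subspaces are a familiar tool for
property~(T)~\cite{DJ02,EJ10}. Sauer and Schesler~\cite{SS26}, building on work
of Nitsche, use a relation like~\eqref{eq:copy} below, which they call
absorption, to obtain commuting projections in an infinite-rank limit.
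Theorem~\ref{thm:angle} is a finite-rank statement in the same spirit, and it
is uniform over all subgroups of~$G$. Our encoding follows the recursive plan
of Spielman's codes~\cite{Spi96}, with graph codes as in~\cite{Tan81,SS96} and
amplification as in~\cite{ABNNR92}. Chapman, Dinur and Lubotzky~\cite{CDL24}
have already constructed good non-commutative codes: sets of $O(k)$ words of
which every proper subgroup misses a constant fraction. We need an operator
version of that property, Theorem~\ref{thm:code}.

\subsection{Outline of contents}

The algorithm is a random walk on $G^r$, where the number $r$ of
\emph{registers} is an absolute constant. A step multiplies a register either
by another register or by an element of a fixed list~$Z$. There are at most
$2^{rL}$ states, so a constant spectral gap gives mixing in $O(L)$ steps. The
problem is to make the gap independent of~$k$.

Section~\ref{sec:prelim} collects known facts. Sections~\ref{sec:indep}
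and~\ref{sec:angle} study the functions on $G^r$ that are invariant under
product replacement. Each subgroup of $G$ fixes a subspace of these functions,
and any two such subspaces are almost perpendicular modulo their intersection.
Section~\ref{sec:transfer} deduces that the projections onto these subspaces
behave almost like the statements ``$X\subseteq H$'' about an unknown
subgroup~$H$, provided one looks at a bounded number of them at a time.

Section~\ref{sec:code} builds $Z$ from $S$. The construction is chosen so that
its analysis combines only such bounded statements with the eigenvalue bound of
an expander. Section~\ref{sec:algorithm} presents the algorithm and proves the
main theorem. Section~\ref{sec:exact} obtains exactly uniform elements and
short random cubes, Section~\ref{sec:lower} proves the lower bounds, and
Section~\ref{sec:slp} gives the application to straight-line programs.

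\section{Preliminaries}
\label{sec:prelim}

Lists may have repeated entries, $|X|$ is the length of the list~$X$, and
averages over a list count multiplicity. The bracket $[\,\cdot\,]$ around a
statement is $1$ if the statement is true and $0$ otherwise.

\subsection{Subproducts and isolating families}

A \emph{subproduct} of $(x_1,\dots,x_m)$ is a product
$x_1^{e_1}\cdots x_m^{e_m}$ with all $e_j\in\{0,1\}$.

\begin{lemma}[\cite{BCFLS91}]
\label{lem:subproduct}
If some $x_j$ lies outside the subgroup $H$, then at least half of the $2^m$
choices of exponents give a subproduct outside~$H$.
\end{lemma}
\begin{proof}
Take the last such $j$ and fix the other exponents. The two remaining
subproducts are $uv$ and $ux_jv$ with $v\in H$. They cannot both lie in~$H$.
\end{proof}

A family of subsets of $\{1,\dots,D\}$ is \emph{$w$-isolating} if every
nonempty set of at most $w$ points meets some member in exactly one point. The
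next lemma is a weak form of a standard bound.

\begin{lemma}
\label{lem:isolate}
For integers $2\le w\le D$ there is a $w$-isolating family with $O(w\log^2D)$
members.
\end{lemma}
\begin{proof}
For each $p=2^{-j}$ with $1\le j\le\lceil\log w\rceil+1$, choose
$\lceil5w\ln D\rceil$ random sets, including each point independently with
probability~$p$. Consider a set of size $s$, where $1\le s\le w$. Some $p$ has
$1/4<sp\le1/2$, and a random set of this density meets it in exactly one point
with probability $sp(1-p)^{s-1}\ge sp(1-sp)\ge3/16$. There are at most $D^w$
sets to consider, and $D^w(13/16)^{5w\ln D}<1$.
\end{proof}

\subsection{Operators and expanders}

Inner product spaces are real and finite-dimensional, and projections are
orthogonal. For symmetric operators, $A\le B$ means that $B-A$ is positive
semidefinite. Diagonalizing $A$ proves the following.

\begin{lemma}
\label{lem:gap}
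Let $A\ge0$ and $A^2\ge\beta A$, where $\beta>0$. Let $Q$ be the projection
onto $(\ker A)^\perp$. Then $A\ge\beta Q$, and $\norm{Av}\ge\beta\norm{Qv}$ for
all~$v$.
\end{lemma}

For every square $n$, the Margulis--Gabber--Galil graph is an explicit
$8$-regular multigraph on $n$ vertices whose adjacency matrix has norm at most
$5\sqrt2$ on the vectors of sum zero~\cite[Section~8]{HLW06}. Let
$\Gamma_i(n)$ be the bipartite multigraph, with $n$ vertices on each side,
whose biadjacency matrix is the $2i$-th power of that matrix. Put
\[
   D_i=64^i,\qquad \lambda_i=(25/32)^i .
\]
Then $\Gamma_i(n)$ is $D_i$-regular, and its biadjacency matrix has norm at
most $\lambda_iD_i$ on the vectors of sum zero.

\begin{lemma}
\label{lem:mixing}
If a vector $f_u$ is attached to each vertex $u$ of $\Gamma_i(n)$, then
\[
  \avg_{\text{edges }uu'}\ip{f_u}{f_{u'}}
  \le\bigl\|\avg_u f_u\bigr\|^2+\lambda_i\avg_u\norm{f_u}^2 .
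\]
\end{lemma}
\begin{proof}
Let $a,b$ be the averages of $f_u$ over the two sides, and let $\alpha,\beta$
be the averages of $\norm{f_u}^2$ over the two sides. The left side is at most
$\ip ab+\lambda_i\sqrt{\alpha\beta}$. Now use $\ip ab\le\norm{(a+b)/2}^2$ and
$\sqrt{\alpha\beta}\le(\alpha+\beta)/2$.
\end{proof}

\subsection{Nielsen moves and property (T)}

A \emph{Nielsen move} on $(x_1,\dots,x_r)$ replaces $x_i$ by $x_ix_j^{\pm1}$ or
by $x_j^{\pm1}x_i$, for some $i\ne j$. There are $4r(r-1)$ moves. Applied to a
basis of the free group $F_r$, they generate the group $\SAut(F_r)$ of
automorphisms that have determinant~$1$ on the abelianization. This group
contains the even permutations of the basis.

Kaluba, Kielak and Nowak bound the Kazhdan constant of $\SAut(F_r)$ with
respect to the Nielsen moves from below by a constant times $r^{-1/2}$. Their
proof is computer-assisted. We use the result in the following equivalent form.

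\begin{theorem}[{\cite[Sections~4 and~5]{KKN21}}]
\label{thm:KKN}
There is an absolute constant $C_0$ such that the following holds for all
$r\ge9$. In any unitary or orthogonal representation of $\SAut(F_r)$, let $\Pi$
be the projection onto the invariant vectors. Then every vector $f$ satisfies
\[
   \norm{f-\Pi f}\le C_0\sqrt r\,\max_\sigma\norm{\sigma f-f},
\]
where $\sigma$ ranges over the Nielsen moves.
\end{theorem}

\section{Near independence of two registers}
\label{sec:indep}

Let $r\ge9$ and let $V$ be the space of real functions on~$G^r$, with the
standard inner product. The Nielsen moves give an action of $\SAut(F_r)$ on
$G^r=\operatorname{Hom}(F_r,G)$, and hence on $V$ by
$\sigma f=f\circ\sigma\inv$. Let $W$ be the subspace of invariant functions and
$\Pi$ the projection onto~$W$. For each register $i$, define a representation
$T_i$ of $G$ on $V$ by
\[
   (T_i(g)f)(x_1,\dots,x_r)=f(x_1,\dots,x_ig,\dots,x_r),
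\]
and extend it linearly to the group algebra $\R G$.

The representations $T_i$ commute with each other, and $T_i$ commutes with
every Nielsen move that does not involve register~$i$. The even permutations of
the registers fix $W$ pointwise, and they permute the $T_i$ doubly transitively
by conjugation. In particular, for $a\in\R G$ the operator
\[
   \Phi(a)=\Pi\,T_i(a)|_W
\]
on $W$ does not depend on~$i$. Finally, if $\sigma$ is the move
$x_1\mapsto x_1x_2$, then substitution gives
\begin{equation}
\label{eq:copy}
   \sigma\,T_2(g)\,\sigma\inv=T_1(g)\,T_2(g)\qquad(g\in G).
\end{equation}

Put $\eta=(2+16C_0^2)/r$. The useful feature of the next estimate is that its
error is relative.

\begin{lemma}
\label{lem:indep}
For all $a,b\in\R G$ and $v,w\in W$,
\[
 \bigl|\ip{T_1(a)v}{T_2(b)w}-\ip{\Phi(a)v}{\Phi(b)w}\bigr|
 \le\eta\,\norm{T_1(a)v}\,\norm{T_1(b)w}.
\]
\end{lemma}
\begin{proof}
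The norms $\alpha=\norm{T_i(a)v}$ and $\beta=\norm{T_i(b)w}$ do not depend
on~$i$. Let $f=\avg_iT_i(a)v$ and $f'=\avg_iT_i(b)w$, so that $\Pi f=\Phi(a)v$
and $\Pi f'=\Phi(b)w$.

A Nielsen move $\sigma$ fixes all but at most two of the $r$ terms of~$f$.
Hence $\norm{\sigma f-f}\le4\alpha/r$, and Theorem~\ref{thm:KKN} gives
$\norm{f-\Pi f}\le4C_0\alpha/\sqrt r$. The same argument applies to~$f'$, so
\[
   \bigl|\ip f{f'}-\ip{\Pi f}{\Pi f'}\bigr|
   =\bigl|\ip{f-\Pi f}{f'-\Pi f'}\bigr|\le16C_0^2\alpha\beta/r .
\]
By double transitivity,
\[
  \ip f{f'}=\Bigl(1-\frac1r\Bigr)\ip{T_1(a)v}{T_2(b)w}
            +\frac1r\ip{T_1(a)v}{T_1(b)w},
\]
which differs from $\ip{T_1(a)v}{T_2(b)w}$ by at most $2\alpha\beta/r$.
\end{proof}

For $g\in G$, put $c_g=1-(g+g\inv)/2\in\R G$ and $A_g=\Phi(c_g)$. We have
$0\le T_i(c_g)\le2I$, and for $v\in W$,
\begin{equation}
\label{eq:Ag}
  \norm{T_1(1-g^{\pm1})v}^2=2\ip{A_gv}v,\qquad
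  \norm{T_1(c_g)v}^2\le2\ip{A_gv}v .
\end{equation}

\begin{lemma}
\label{lem:element}
For every $g\in G$, we have $A_g^2\ge(1-2\eta)A_g$.
\end{lemma}
\begin{proof}
Let $v\in W$, $a=1-g$ and $b=1-g\inv$. By~\eqref{eq:copy},
$\ip{T_1(g)T_2(g)v}v=\ip{T_2(g)v}v$. Therefore
\[
 \ip{T_1(a)v}{T_2(b)v}
 =\ip{(I-T_1(g)-T_2(g)+T_1(g)T_2(g))v}{v}=\ip{A_gv}v .
\]
Also
$\ip{\Phi(a)v}{\Phi(b)v}\le\norm{(\Phi(a)v+\Phi(b)v)/2}^2=\norm{A_gv}^2$.
Lemma~\ref{lem:indep} and~\eqref{eq:Ag} now give
$\ip{A_gv}v\le\norm{A_gv}^2+2\eta\ip{A_gv}v$.
\end{proof}

\section{Angles between the fixed spaces of subgroups}
\label{sec:angle}

Assume that $r$ is large enough that $\eta\le1/40$. For $X\subseteq G$, let
\[
   W(X)=\{v\in W:\ T_1(g)v=v\text{ for all }g\in X\}.
\]
By symmetry, any $T_i$ may be used here in place of~$T_1$. Let $P(X)$ be the
projection of $W$ onto $W(X)$, and let $Q(X)=I-P(X)$. The kernel of $A_g$ is
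$W(\{g\})$. So Lemmas~\ref{lem:gap} and~\ref{lem:element} give
$A_g\ge\frac12Q(\{g\})$, that is,
\begin{equation}
\label{eq:move}
   \norm{T_1(g)v-v}^2\ge\ip{Q(\{g\})v}v\qquad(v\in W).
\end{equation}

For a subgroup $K$, put $q_K=\avg_{g\in K}c_g=1-\avg_{g\in K}g$ and
$M_K=\Phi(q_K)$. The operator $T_i(q_K)$ is the projection onto the orthogonal
complement of the vectors fixed by $T_i(K)$. Hence $0\le M_K\le I$,
$\ip{M_Kv}v=\norm{T_1(q_K)v}^2$ and $\ker M_K=W(K)$.

\begin{lemma}
\label{lem:subgroup}
For every subgroup $K$, we have $M_K^2\ge\frac15M_K$.
\end{lemma}
\begin{proof}
Let $v\in W$ and $g\in K$. We have $0\le T_i(c_g)\le2T_i(q_K)$. Since $T_1$ and
$T_2$ commute, it follows that $T_1(c_g)T_2(c_g)\le4T_1(q_K)T_2(q_K)$.
Lemmas~\ref{lem:indep} and~\ref{lem:element} and~\eqref{eq:Ag} give
\begin{align*}
 \ip{T_1(c_g)v}{T_2(c_g)v}&\ge\norm{A_gv}^2-2\eta\ip{A_gv}v
      \ge(1-4\eta)\ip{A_gv}v,\\
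 \ip{T_1(q_K)v}{T_2(q_K)v}&\le\norm{M_Kv}^2+\eta\ip{M_Kv}v .
\end{align*}
Averaging over $g\in K$ yields $(1-4\eta)M_K\le4M_K^2+4\eta M_K$. Finally,
$(1-8\eta)/4\ge1/5$.
\end{proof}

The next theorem is the key step. Its bound does not depend on $G$, on the
subsets, or on the number of elements needed to generate them.

\begin{theorem}
\label{thm:angle}
For all $X,X'\subseteq G$,
\[
   \norm{P(X')P(X)-P(X\cup X')}\le30\eta .
\]
\end{theorem}
\begin{proof}
Write $q,M,P,Q$ for the objects attached to the subgroup $\gen X$, and use
primes for those attached to~$\gen{X'}$. Let $v\in W(X)$, so that $T_2(q)v=0$.
For every $w\in W$,
\[
   \ip{T_1(q')v}{T_2(q)w}=\ip{T_1(q')T_2(q)v}{w}=0 .
\]
By Lemma~\ref{lem:indep}, $|\ip{M'v}{Mw}|\le\eta\ip{M'v}v^{1/2}\norm w$. Thus
$\norm{MM'v}\le\eta\ip{M'v}v^{1/2}$, and Lemmas~\ref{lem:gap}
and~\ref{lem:subgroup} give
\begin{equation}
\label{eq:leak}
   \norm{QM'v}\le5\eta\ip{M'v}v^{1/2}\le5\eta\norm v\qquad(v\in W(X)).
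\end{equation}

Let $A$ be the restriction of $PM'$ to $W(X)$. It is positive semidefinite,
with $\ip{Av}v=\ip{M'v}v$ and kernel $W(X\cup X')$. By
Lemma~\ref{lem:subgroup} and~\eqref{eq:leak},
\[
  \norm{Av}^2=\norm{M'v}^2-\norm{QM'v}^2
  \ge\bigl(\tfrac15-25\eta^2\bigr)\ip{Av}v\ge\tfrac16\ip{Av}v .
\]
Now suppose that $v\in W(X)$ is orthogonal to $W(X\cup X')$. Then $v=Au$ for
some $u\in W(X)$ with $\norm u\le6\norm v$. Since $P'M'=0$, we have
$P'v=P'(I-Q)M'u=-P'QM'u$. So~\eqref{eq:leak} gives
$\norm{P'v}\le30\eta\norm v$. This proves the theorem, because
$P'P-P(X\cup X')=P'\bigl(P-P(X\cup X')\bigr)$.
\end{proof}

\section{Transferring inequalities from subgroups to projections}
\label{sec:transfer}

This section and the next use only the following properties of the projections.

\begin{definition}
A \emph{$\theta$-Boolean family} assigns to each $X\subseteq G$ a projection
$P(X)$ on a fixed space, such that for all $X,X'\subseteq G$:
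\begin{enumerate}
\item[(i)] $P(\emptyset)=I$ and $P(X)=P(\gen X)$;
\item[(ii)] the range of $P(X\cup X')$ is the intersection of the ranges of
$P(X)$ and $P(X')$;
\item[(iii)] $\norm{P(X)P(X')-P(X\cup X')}\le\theta$.
\end{enumerate}
We always write $Q(X)=I-P(X)$.
\end{definition}

By (i) and~(ii), $Q(X)\le Q(X')$ whenever $X\subseteq\gen{X'}$. The family of
Section~\ref{sec:angle} is $30\eta$-Boolean. Each subgroup $H$ gives a
$0$-Boolean family on a line, with $Q(X)=[X\not\subseteq H]$. The next lemma
reduces inequalities with few terms to this last example.

\begin{lemma}[transfer]
\label{lem:transfer}
Let $X_1,\dots,X_m\subseteq G$ have union $X$, and put
$X_J=\bigcup_{j\in J}X_j$ for $J\subseteq\{1,\dots,m\}$. Let $a_J$ be real
numbers with $\sum_J|a_J|\le\alpha$, and suppose that
$\sum_Ja_J[X_J\not\subseteq H]\ge0$ for every subgroup $H$ of~$G$. Then every
$\theta$-Boolean family satisfies
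\[
   \sum_Ja_JQ(X_J)\ge-8^m\alpha\theta\,Q(X).
\]
\end{lemma}
\begin{proof}
For $U\subseteq\{1,\dots,m\}$, define the symmetric operator
\[
   E_U=\sum_{J\supseteq U}(-1)^{|J\setminus U|}P(X_J).
\]
M\"obius inversion gives $P(X_J)=\sum_{U\supseteq J}E_U$, and in particular
$I=\sum_UE_U$. Hence
\[
  \sum_Ja_JQ(X_J)=\sum_Ub_UE_U,\qquad\text{where }
  b_U=\sum_{J\not\subseteq U}a_J .
\]
It suffices to show that each of the $2^m$ terms $b_UE_U$ is at least
$-4^m\alpha\theta\,Q(X)$.

If $U=\{1,\dots,m\}$, then $b_U=0$. If $X_j\subseteq\gen{X_U}$ for some
$j\notin U$, then the terms of $E_U$ cancel in pairs $J$, $J\cup\{j\}$, and
$E_U=0$. Consider any other~$U$. The subgroup $H=\gen{X_U}$ contains $X_J$
exactly when $J\subseteq U$, so the hypothesis gives $0\le b_U\le\alpha$.

Expand $E_U^2$ and replace each of its at most $4^m$ products
$P(X_J)P(X_{J'})$ by $P(X_{J\cup J'})$. The result is $E_U$, since
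$\prod_{j\in U}t_j\prod_{j\notin U}(1-t_j)$ is idempotent when the $t_j$ are
commuting idempotents. Thus $\norm{E_U^2-E_U}\le4^m\theta$, and so
$E_U\ge-4^m\theta I$. The signs in $E_U$ sum to zero, so $E_U$ vanishes on the
range of $P(X)$. Therefore $E_U\ge-4^m\theta\,Q(X)$.
\end{proof}

For example, the union bound transfers to
\begin{equation}
\label{eq:union}
   Q(X\cup X')\le Q(X)+Q(X')+192\,\theta\,Q(X\cup X').
\end{equation}

\section{Encoding the generators}
\label{sec:code}

Fix a $\theta$-Boolean family. For a list $X$, the notation $Q(X)$ refers to
the set of its entries, and we put
\[
   \Delta(X)=\avg_{x\in X}Q(\{x\}).
\]
For the family attached to a subgroup $H$, this is the fraction of the entries
that lie outside~$H$. We want to turn $X$ into a list $Z$ with
$\Delta(Z)\ge\gamma Q(X)$ for a constant $\gamma>0$. In this section, ``for
small~$\theta$'' means for all $\theta$ below a positive absolute constant. We
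will use only two values of the index~$i$, both absolute constants.

Let $X$ have length $nD_i$, where $n$ is a power of~$4$. Place its entries on
the edges of $\Gamma_i(n)$ in a fixed order. Let $X_u$ be the list of the $D_i$
entries at the vertex~$u$, and put
\[
   B_i(X)=\avg_uQ(X_u).
\]
By~(ii), the kernel of $B_i(X)$ is the range of $P(X)$.

\begin{lemma}
\label{lem:graph}
If $\theta\le\lambda_i/8196$, then $B=B_i(X)$ satisfies
$\Delta(X)\le B^2+2\lambda_iB$.
\end{lemma}
\begin{proof}
Let $x$ be the entry on an edge $uu'$. Write $Q_u=Q(X_u)$ and
$Q_\cup=Q(X_u\cup X_{u'})$. Since $x$ belongs to both lists, every subgroup $H$
satisfies
\[
  [x\notin H]\le[X_u\not\subseteq H]+[X_{u'}\not\subseteq H]
                 -[X_u\cup X_{u'}\not\subseteq H].
\]
Lemma~\ref{lem:transfer}, with $m=3$ and $\alpha=4$, gives
\[
   Q(\{x\})\le Q_u+Q_{u'}-Q_\cup+2048\,\theta\,Q_\cup .
\]
We have $Q_uQ_{u'}=Q_u+Q_{u'}-Q_\cup+F$, where
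$F=P(X_u)P(X_{u'})-P(X_u\cup X_{u'})$. Here $\norm F\le\theta$ and
$F=Q_\cup FQ_\cup$. So for every vector~$v$,
\[
  \ip{Q(\{x\})v}v\le\ip{Q_uv}{Q_{u'}v}+2049\,\theta\ip{Q_\cup v}v .
\]
Average over the edges. By Lemma~\ref{lem:mixing} with $f_u=Q_uv$, the first
term contributes at most $\norm{Bv}^2+\lambda_i\ip{Bv}v$.
By~\eqref{eq:union}, $Q_\cup\le2(Q_u+Q_{u'})$, so the second term contributes
at most $8196\,\theta\ip{Bv}v$.
\end{proof}

\subsection{Amplification}

Let $d=D_{16}=2^{96}$, and note that $\lambda_{16}<1/48$. Put $R=2^{d+2}/d$,
which is a power of~$4$. Let $Z$ be a list of length $nd$, with $n$ a power
of~$4$, placed on $\Gamma_{16}(n)$. Define $\Amp(Z)$ by listing all $2^d$
subproducts of $Z_u$ for each of the $2n$ vertices~$u$. Its length is $R|Z|/2$.

\begin{lemma}
\label{lem:amp}
For small $\theta$, if $\Delta(Z)\ge\gamma Q(Z)$ with $0<\gamma\le1/288$, then
$\Delta(\Amp(Z))\ge4\gamma Q(Z)$.
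\end{lemma}
\begin{proof}
Let $B=B_{16}(Z)$. By Lemma~\ref{lem:graph}, every eigenvalue $\beta$ of $B$ on
the range of $Q(Z)$ satisfies $\beta^2+\beta/24\ge\gamma$. Since
$(12\gamma)^2+12\gamma/24\le\gamma$, this forces $\beta\ge12\gamma$. So
$B\ge12\gamma Q(Z)$.

The subproducts of $Z_u$ generate $\gen{Z_u}$. Apply
Lemma~\ref{lem:transfer}, with $m=2^d$, to the inequality of
Lemma~\ref{lem:subproduct}. For small $\theta$, it shows that the average of
$Q(\{y\})$ over the subproducts $y$ of $Z_u$ is at least $\frac13Q(Z_u)$.
Averaging over $u$ gives $\Delta(\Amp(Z))\ge\frac13B$.
\end{proof}

\subsection{Hashing}

Amplification lengthens a list, so we first shorten the list by the factor~$R$.
Since $\lambda_iD_i=50^i$ and $D_i=64^i$, Lemma~\ref{lem:isolate} lets us fix
an index $i_0$ for which $D=D_{i_0}$ and $\lambda=\lambda_{i_0}$ have these
properties: $8\lambda\le1$, $D\ge Rd$, and there is an $8\lambda D$-isolating
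family $\mathcal F$ of at most $D/(2R)$ subsets of $\{1,\dots,D\}$.

Let $X$ be a list of length $nD$, with $n$ a power of~$4$, placed on
$\Gamma_{i_0}(n)$. Each member of $\mathcal F$ selects a set of positions in
$X_u$, and hence a subproduct. Let $Y_u$ be the list of these subproducts.
Define $\Hash(X)$ by concatenating the $2n$ lists $Y_u$ and padding with
identity elements to length $|X|/R$.

It is essential in the next lemma that the coefficient of $Q(Y)$ does not
depend on $R$ or~$D$.

\begin{lemma}
\label{lem:hash}
For small $\theta$, the list $Y=\Hash(X)$ satisfies
\[
   Q(X)\le2Q(Y)+\frac{1}{4\lambda^2}\Delta(X).
\]
\end{lemma}
\begin{proof}
For $U\subseteq G$, let $P'(U)$ be the restriction of $P(U\cup Y)$ to the range
of $P(Y)$. This is again a $\theta$-Boolean family. We mark its operators with
primes, and put $B'=B'_{i_0}(X)$.

For every vertex $u$ and every subgroup $H$,
\begin{equation}
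\label{eq:local}
  \avg_{x\in X_u}[x\notin H]+[Y_u\not\subseteq H]
  \ge8\lambda\,[X_u\not\subseteq H].
\end{equation}
This needs proof only when the number of entries of $X_u$ outside $H$ is
between $1$ and $8\lambda D$. In that case some entry of $Y_u$ is a product
with exactly one factor outside~$H$, and so it lies outside~$H$.

Transfer~\eqref{eq:local} to the primed family, with $m=D+1$. We have
$Q'(Y_u)=0$ and $Q'(X_u\cup Y_u)=Q'(X_u)$. So
$\Delta'(X_u)\ge4\lambda Q'(X_u)$ for small~$\theta$. Averaging over $u$ and
using Lemma~\ref{lem:graph},
\[
   4\lambda B'\le\Delta'(X)\le B'^2+2\lambda B' .
\]
Lemma~\ref{lem:gap} gives $B'\ge2\lambda Q'(X)$, and therefore
$\Delta'(X)\ge8\lambda^2Q'(X)$.

Extended by zero to the whole space, $Q'(U)$ is $Q(U\cup Y)-Q(Y)$. Using
$Y\subseteq\gen X$ and~\eqref{eq:union}, we obtain
\[
  8\lambda^2\bigl(Q(X)-Q(Y)\bigr)
  \le\avg_{x\in X}\bigl(Q(\{x\}\cup Y)-Q(Y)\bigr)
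  \le\Delta(X)+192\,\theta\,Q(X).
\]
The lemma follows once $192\,\theta\le4\lambda^2$.
\end{proof}

\subsection{The recursion}

Let the length of $X$ be a power of~$4$. Define a list $\Enc(X)$ of length
$4|X|$ by concatenation:
\[
 \Enc(X)=
 \begin{cases}
   X,\ X,\ X,\ X & \text{if }|X|<D,\\
   X,\ X,\ \Amp(\Enc(\Hash(X))) & \text{if }|X|\ge D.
 \end{cases}
\]
In the second case, $\Enc(\Hash(X))$ has length $4|X|/R$, which is a power
of~$4$ and at least~$d$. So its amplification is defined and has length $2|X|$.
In both cases $\Enc(X)$ generates~$\gen X$.

\begin{theorem}
\label{thm:code}
The list $\Enc(X)$ can be computed with $O(|X|)$ multiplications. There are
absolute constants $\theta_0,\gamma>0$ such that every $\theta_0$-Boolean
family satisfies
\[
   \Delta(\Enc(X))\ge\gamma\,Q(X).
\]
\end{theorem}
\begin{proof}
Outside the recursive call, one computes $O(|X|)$ products of bounded length.
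The recursive call is on a list of length $|X|/R$. So the total cost is
$O(|X|)$.

Put $\gamma=1/(2D)$. Then $\gamma\le1/288$, and $\gamma\le2\lambda^2$ because
$\lambda^2D\ge1$. Choose $\theta_0$ small enough for Lemmas~\ref{lem:amp}
and~\ref{lem:hash}, and with $8^DD\theta_0\le1/2$. We use induction on~$|X|$.

If $|X|<D$, transfer the inequality
$\sum_{x\in X}[x\notin H]\ge[X\not\subseteq H]$. This gives
$|X|\Delta(X)\ge\frac12Q(X)$, which suffices.

If $|X|\ge D$, let $Y=\Hash(X)$ and $Z=\Enc(Y)$. Then $Q(Z)=Q(Y)$, and
$\Delta(Z)\ge\gamma Q(Z)$ by induction. Lemmas~\ref{lem:amp}
and~\ref{lem:hash} give
\begin{align*}
 \Delta(\Enc(X))&=\tfrac12\Delta(X)+\tfrac12\Delta(\Amp(Z))\\
 &\ge\gamma\Bigl(\frac1{4\lambda^2}\Delta(X)+2Q(Y)\Bigr)\ge\gamma\,Q(X).
 \qedhere
\end{align*}
\end{proof}

\section{Coded product replacement for $\eps$-uniform random generation}
\label{sec:algorithm}

Fix $r\ge9$ so large that $\eta\le1/40$ and $30\eta\le\theta_0$. This is an
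absolute constant.

\subsection{Algorithm}

The constant $\rho>0$ below comes from Lemma~\ref{lem:main}.

\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textbf{Algorithm Coded-Product-Replacement}\\
INPUT: generators $S$ of $G$; an integer $L\ge\log|G|$; $0<\eps\le1$\\
OUTPUT: an $\eps$-uniform element of $G$\\
PRECOMPUTATION (once):\\
\>Pad $S$ with identity elements until its length is a power of $4$\\
\>Let $Z=\Enc(S)$\\
SAMPLING:\\
\>Let $x_1=\dots=x_r=1$\\
\>Repeat $\lceil(rL+\log(1/\eps))/\rho\rceil$ times, choosing one of three actions:\\
\>\>with probability $1/2$, do nothing\\
\>\>with probability $1/4$, apply a uniformly random Nielsen move\\
\>\>with probability $1/4$, replace $x_1$ by $x_1z^{\pm1}$,\\
\>\>\>for a uniformly random entry $z$ of $Z$ and a uniformly random sign\\
\>Return $x_1$
\end{tabbing}

\subsection{Overview of proof}

We must show that a random step moves every function of sum zero by a fixed
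proportion of its norm. The Nielsen moves do this for the component orthogonal
to~$W$, by property~(T). The entries of $Z$ do it for the component in~$W$, by
Theorems~\ref{thm:angle} and~\ref{thm:code}.

\subsection{Proof}

The transition operator of one step is
\[
  N=\frac12I+\frac14\avg_\sigma\sigma
     +\frac18\avg_{z\in Z}\bigl(T_1(z)+T_1(z\inv)\bigr),
\]
where $\sigma$ ranges over the Nielsen moves. It is symmetric, and
$0\le N\le I$. Let $J$ be the projection onto the constant functions.

\begin{lemma}
\label{lem:main}
There is an absolute constant $\rho>0$ with $\norm{N-J}\le1-\rho$.
\end{lemma}
\begin{proof}
Let $f\in V$ have sum zero. It suffices to show $\norm f^2=O(\mathcal E)$,
where
\[
  \mathcal E=\ip{(I-N)f}f
  =\frac18\avg_\sigma\norm{\sigma f-f}^2
   +\frac18\avg_{z\in Z}\norm{T_1(z)f-f}^2 .
\]
Write $f=v+u$ with $v=\Pi f$. There are fewer than $4r^2$ Nielsen moves, so
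Theorem~\ref{thm:KKN} gives $\norm u^2\le32C_0^2r^3\mathcal E$.

A function in $W(S)=W(G)$ is fixed by every $T_i(G)$, and so it is constant.
The function $v$ has sum zero, since the constants lie in~$W$. Hence $Q(S)v=v$.
By Theorem~\ref{thm:angle}, the family of Section~\ref{sec:angle} is
$\theta_0$-Boolean. Theorem~\ref{thm:code} and~\eqref{eq:move} therefore give
\begin{align*}
  \gamma\norm v^2\le\ip{\Delta(Z)v}v
  &\le\avg_{z\in Z}\norm{T_1(z)v-v}^2\\
  &\le2\avg_{z\in Z}\norm{T_1(z)f-f}^2+8\norm u^2
   \le16\,\mathcal E+8\norm u^2 .
\end{align*}
So $\norm f^2=\norm v^2+\norm u^2=O(\mathcal E)$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $G$ be a black box group with $k$ generators and $|G|\le2^L$. After a
deterministic precomputation of $O(k)$ group operations, for any $0<\eps\le1$
one can produce independent $\eps$-uniform elements of $G$ using
$O(L+\log(1/\eps))$ group operations each. The implied constants are absolute,
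and no identity tests are used.
\end{theorem}
\begin{proof}
The padded list has length less than $4k$, so Theorem~\ref{thm:code} bounds the
precomputation. Each step of the walk uses at most two group operations. By
Lemma~\ref{lem:main}, every entry of the matrix $N^t-J=(N-J)^t$ has absolute
value at most $(1-\rho)^t\le2^{-\rho t}$. For the number of steps $t$ in the
algorithm, this is at most $\eps|G|^{-r}$. So $(x_1,\dots,x_r)$ is
$\eps$-uniform on~$G^r$, and $x_1$ is $\eps$-uniform on~$G$.
\end{proof}

\section{Constructing uniform elements and short cubes}
\label{sec:exact}

The cost is additive in $\log(1/\eps)$, so an exponentially small error costs
only a constant factor. Such an error can be removed by the familiar device of
a slow correction that is rarely run.

\begin{corollary}
\label{cor:exact}
An exactly uniform element of $G$ can be produced with an expected $O(k+L)$
group operations.
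\end{corollary}
\begin{proof}
Let $\mu$ be the output distribution of the algorithm for $\eps=4^{-L}$. Then
$\nu(g)=\bigl((1+\eps)/|G|-\mu(g)\bigr)/\eps$ is a probability distribution,
and $(\mu+\eps\nu)/(1+\eps)$ is uniform.

With probability $1/(1+\eps)$, run the algorithm. Otherwise, construct the
labelled Cayley graph of $G$ by breadth-first search, using $O(k|G|^2)$ group
operations. The graph determines the multiplication table, and hence $\mu$
and~$\nu$, without further calls to the oracle. Then draw from~$\nu$. This
second branch contributes $O(\eps k|G|^2)=O(k)$ to the expected cost.
\end{proof}

The precomputations of \cite{Bab91,Coo02,Dix08} end with a \emph{random cube}
$h_1^{e_1}\cdots h_n^{e_n}$, where the $h_j$ are fixed and the $e_j$ are
independent uniform bits. Erd\H os and R\'enyi~\cite{ER65} studied such cubes
for independent uniform~$h_j$. Drawing the $h_j$ independently would take us
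back to a quadratic cost, but they can be read off a single walk.

\begin{theorem}
\label{thm:cube}
Let $0<\eps,\delta<1$ and
$n=\lceil3L+3\log(1/\eps)+\frac32\log(2/\delta)\rceil$. With $O(k+n)$ group
operations, one can construct $h_1,\dots,h_n$ whose random cube is
$\eps$-uniform with probability at least $1-\delta$.
\end{theorem}
\begin{proof}
Choose a constant $s$ with $\norm{N^s-J}\le1/16$. After $t_0=O(L)$ steps, each
state of the walk has probability at most $2|G|^{-r}$. Let $h_j$ be the value
of $x_1$ at time $t_0+(2j-1)s$.

Given the $h_j$, let $Y$ and $Y'$ be independent copies of the cube, and put
\[
  \Psi=\sum_{g\in G}\bigl(\Pr(Y=g)-1/|G|\bigr)^2=\Pr(Y\inv Y'=1)-1/|G| .
\]
Let $U$ be the space of functions on $G$ with sum zero. Let $\varphi\in U$ be
the indicator of the identity minus $1/|G|$, so $\norm\varphi\le1$. Let $A(h)$
be the average of the four orthogonal operators on $U$ induced by the
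permutations $y\mapsto h^{-e}yh^{e'}$, where $e,e'\in\{0,1\}$. Then
\[
   \Psi=\ip{A(h_n)\cdots A(h_1)\varphi}{\varphi}.
\]
The two operators with $e\ne e'$ average to zero over $h\in G$. Hence
$\norm{\avg_hA(h)}\le1/2$.

Consider the functions $F\colon G^r\to U$, with squared norm
$\avg_x\norm{F(x)}^2$. The operators $N$ and $J$ act on them, and so does the
contraction defined by $(\tilde AF)(x)=A(x_1)F(x)$. We have
\[
  \norm{N^s\tilde AN^s}\le\norm{J\tilde AJ}+2\norm{N^s-J}\le5/8 .
\]
Regard $\varphi$ as a constant function on~$G^r$. If the state at time $t_0$
were uniform, then by the symmetry of $N$ the expectation of $\Psi$ would be
$\ip{(N^s\tilde AN^s)^n\varphi}\varphi\le(5/8)^n$. Since $\Psi\ge0$, its true
expectation is at most $2(5/8)^n\le2\cdot2^{-2n/3}\le\delta\eps^2/|G|^2$. By
Markov's inequality, $\Psi\le\eps^2/|G|^2$ with probability at least
$1-\delta$. In that case the cube is $\eps$-uniform.
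\end{proof}

Each further element then costs fewer than $n$ multiplications, so the large
constant is paid only once.

\section{Lower bounds}
\label{sec:lower}

We consider algorithms that learn about $G$ only through identity tests, and
that handle only the identity, the generators and the results of earlier
operations. The algorithms of this paper, and the earlier ones discussed in the
introduction, are of this kind.

\begin{theorem}
\label{thm:lower}
Suppose that such an algorithm returns a $1/2$-uniform element whenever it is
given $L$ and $k$ generators of a group of order at most~$2^L$.
\begin{enumerate}
\item[(a)] On some input, it uses more than $k/16-1$ operations with
probability at least~$1/8$.
\item[(b)] Let $L$ be large. On a cyclic group of prime order
$p\in(2^{L-1},2^L]$, it uses more than $L-5$ operations with probability at
least~$1/2$. The same holds on some cyclic group of order $O(L^2\log L)$.
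\end{enumerate}
\end{theorem}
\begin{proof}
(a) We may assume $k\ge8$. Put $t=\lfloor k/16-1/2\rfloor$. Let input $j$ be
the group of order~$2$, with only the $j$-th generator nontrivial. Fix the
random choices, and follow the algorithm for at most $t$ operations on a list
of $k$ identity elements. At most $2t+1\le k/8$ generators occur as operands or
as the output. If the $j$-th generator is not among them, then on input $j$ the
algorithm either exceeds $t$ operations or returns the identity. For some $j$
this has probability at least~$7/8$. But the identity is returned with
probability at most~$3/4$.

(b) Let all $k$ generators equal a generator $g$ of the cyclic group, and put
$t=L-5$. The first $t$ operations produce only powers $g^e$ with $|e|\le2^t$.
In the group of order~$p$, these have total output probability at most
$2^{t+2}\cdot3/(2p)\le3/8$. So the algorithm exceeds $t$ operations with
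probability at least~$5/8$.

During those $t$ operations, an identity test on $g^e$ succeeds only if $e=0$.
For fixed random choices, the run on a group of prime order $p'$ therefore
begins in the same way, unless $p'$ divides one of the nonzero exponents
tested. There are at most $t^2$ such primes. So for one of the first $8L^2$
primes $p'$, the two runs agree up to this point with probability at
least~$7/8$. This prime is $O(L^2\log L)$, and it is below $2^L$ for large~$L$.
\end{proof}

Thus Corollary~\ref{cor:exact} is optimal up to a constant factor, and so is
the total cost of one element in Theorem~\ref{thm:main} for
$2^{-L}\le\eps\le1/2$. Part~(b) also shows that the cost must depend on the
known bound~$L$, even if the true group order is much smaller.

\begin{remark}
More precomputation reduces the cost per element. Fix $\eps$ and $\delta$ in
Theorem~\ref{thm:cube}. For $1\le b\le L$, split the cube into blocks of
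length~$b$ and tabulate the subproducts of each block. The precomputation
becomes $O(k+2^bL)$, and each element costs $O(L/b)$ operations. This tradeoff
is also optimal. In $(\mathbb Z/2\mathbb Z)^L$ with $k=L$, suppose that
$s=O(2^bL)$ elements are stored. With fewer than $t\le s$ further operations
one reaches only sums of at most $t$ stored elements, and there are at most
$(es/t)^t$ such sums. Reaching all $2^L$ elements requires $t=\Omega(L/b)$.
\end{remark}

\section{Straight-line programs}
\label{sec:slp}

A \emph{straight-line program} over $S$ is a sequence of group elements, each
of which is a member of~$S$, the inverse of an earlier term, or the product of
two earlier terms. The reachability lemma of Babai and
Szemer\'edi~\cite{BS84} says that every element of $G=\gen S$ occurs in a
program of length at most $(1+\log|G|)^2$. See~\cite{STW26} for recent
refinements. Our algorithm gives a logarithmic bound for all finite groups.

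\begin{corollary}
Let $G$ be a nontrivial finite group with any generating set~$S$. Every element
of $G$ occurs in a straight-line program over $S$ of length $O(\log|G|)$.
\end{corollary}
\begin{proof}
A minimal generating subset of $S$ has $k\le\log|G|$ elements. Run the
algorithm on it with $L=\lceil\log|G|\rceil$ and $\eps=1/2$. Every run is a
straight-line program of length $O(\log|G|)$, and every element is returned
with positive probability.
\end{proof}

Cyclic groups show that this order of growth cannot be improved.

\section{Conclusion}

A uniform random element of a black box group with $k$ generators and order at
most $2^L$ costs $\Theta(k+L)$ group operations in expectation. The same
number of operations suffices to build a nearly uniform random cube of length
$O(L)$.

The constants proved here rule out any practical use. Most of the loss comes
from the factor $8^m$ in Lemma~\ref{lem:transfer}, which is applied with a very
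large~$m$ and so forces a huge number of registers. We do not know whether a
small number of registers gives a constant spectral gap. Nor do we know whether
$Z$ can be replaced by an arbitrary list of which every proper subgroup misses
a constant fraction.

\begin{thebibliography}{ABNNR92}

\bibitem[ABNNR92]{ABNNR92}
N.~Alon, J.~Bruck, J.~Naor, M.~Naor and R.~M. Roth.
Construction of asymptotically good low-rate error-correcting codes through
pseudo-random graphs.
{\em IEEE Trans. Inform. Theory}, 38:509--516, 1992.

\bibitem[Bab91]{Bab91}
L.~Babai.
Local expansion of vertex-transitive graphs and random generation in finite
groups.
In {\em Proc. 23rd ACM STOC}, pages 164--174, 1991.

\bibitem[BCFLS91]{BCFLS91}
L.~Babai, G.~Cooperman, L.~Finkelstein, E.~M. Luks and \'A.~Seress.
Fast Monte Carlo algorithms for permutation groups.
In {\em Proc. 23rd ACM STOC}, pages 90--100, 1991.

\bibitem[BS84]{BS84}
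L.~Babai and E.~Szemer\'edi.
On the complexity of matrix group problems, I.
In {\em Proc. 25th IEEE FOCS}, pages 229--240, 1984.

\bibitem[CDL24]{CDL24}
M.~Chapman, I.~Dinur and A.~Lubotzky.
Non-commutative error correcting codes and proper subgroup testing.
arXiv:2406.17372, 2024.

\bibitem[CLMNO95]{CLMNO95}
F.~Celler, C.~R. Leedham-Green, S.~Murray, A.~Niemeyer and E.~A. O'Brien.
Generating random elements of a finite group.
{\em Comm. Algebra}, 23:4931--4948, 1995.

\bibitem[Coo02]{Coo02}
G.~Cooperman.
Towards a practical, theoretically sound algorithm for random generation in
finite groups.
arXiv:math/0205203, 2002.

\bibitem[Dix08]{Dix08}
J.~D. Dixon.
Generating random elements in finite groups.
{\em Electron. J. Combin.}, 15:R94, 2008.

\bibitem[DJ02]{DJ02}
J.~Dymara and T.~Januszkiewicz.
Cohomology of buildings and their automorphism groups.
{\em Invent. Math.}, 150:579--627, 2002.

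\bibitem[EJ10]{EJ10}
M.~Ershov and A.~Jaikin-Zapirain.
Property (T) for noncommutative universal lattices.
{\em Invent. Math.}, 179:303--347, 2010.

\bibitem[ER65]{ER65}
P.~Erd\H os and A.~R\'enyi.
Probabilistic methods in group theory.
{\em J. Analyse Math.}, 14:127--138, 1965.

\bibitem[HLW06]{HLW06}
S.~Hoory, N.~Linial and A.~Wigderson.
Expander graphs and their applications.
{\em Bull. Amer. Math. Soc.}, 43:439--561, 2006.

\bibitem[KKN21]{KKN21}
M.~Kaluba, D.~Kielak and P.~W. Nowak.
On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$.
{\em Ann. of Math.}, 193:539--562, 2021. arXiv:1812.03456.

\bibitem[KNO19]{KNO19}
M.~Kaluba, P.~W. Nowak and N.~Ozawa.
$\mathrm{Aut}(F_5)$ has property (T).
{\em Math. Ann.}, 375:1169--1191, 2019.

\bibitem[LP01]{LP01}
A.~Lubotzky and I.~Pak.
The product replacement algorithm and Kazhdan's property (T).
{\em J. Amer. Math. Soc.}, 14:347--363, 2001.

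\bibitem[MM25]{MM25}
M.~Marcinkowski and P.~Mizerka.
Sampling elements of a finite group: efficiency of the product replacement
algorithm with an accumulator.
arXiv:2512.18302, 2025.

\bibitem[Spi96]{Spi96}
D.~A. Spielman.
Linear-time encodable and decodable error-correcting codes.
{\em IEEE Trans. Inform. Theory}, 42:1723--1731, 1996.

\bibitem[SS96]{SS96}
M.~Sipser and D.~A. Spielman.
Expander codes.
{\em IEEE Trans. Inform. Theory}, 42:1710--1722, 1996.

\bibitem[SS26]{SS26}
R.~Sauer and E.~Schesler.
Higher Brin--Thompson groups are Kazhdan. With an appendix by
F.~Fournier-Facio.
arXiv:2610.09524, 2026.

\bibitem[STW26]{STW26}
F.~Stober, A.~Thumm and A.~Wei\ss.
Efficient compression in semigroups.
arXiv:2601.04747, 2026.

\bibitem[Tan81]{Tan81}
R.~M. Tanner.
A recursive approach to low complexity codes.
{\em IEEE Trans. Inform. Theory}, 27:533--547, 1981.

\end{thebibliography}
\end{document}
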